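\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\head}[1]{\medskip\noindent\emph{#1}\ }

\title[Polynomial mixing of edge flips]{Polynomial mixing of edge flips on
triangulations and $p$-angulations via two-type trees with prescribed content}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

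\begin{abstract}
The flip walk on triangulations of the sphere with $n$ faces picks an edge at
random and replaces it by the other diagonal of the surrounding quadrilateral.
We prove that its mixing time is bounded by a polynomial in $n$. The same holds
for $p$-angulations of any fixed orientable surface, for every $p\ge3$ (the maps
being bipartite when $p$ is even).

The proof codes maps by trees with two types of vertices. Once the number of
vertices of each kind is prescribed, such a tree splits into two one-type
structures, and this yields a Poincar\'e inequality for cut-and-paste moves on
trees. A single such move may change a large part of the map, but we show that
it can be carried out by flips with polynomial congestion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model and motivation}
This article concerns the speed at which random edge flips bring a map to
equilibrium. Fix integers $p\ge3$ and $g\ge0$. A \emph{$p$-angulation} of genus
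$g$ is a map on the closed orientable surface of genus $g$ all of whose faces
have degree $p$. Loops and multiple edges are allowed. For $pn$ even, let
$\fM_n$ be the set of $p$-angulations of genus $g$ with $n$ faces, rooted at an
oriented edge. When $p$ is even we keep only the bipartite ones. This is
automatic on the sphere, and in positive genus some restriction is unavoidable,
because flips preserve bipartiteness.

Given an edge $e$ and a direction (clockwise or counterclockwise), the
\emph{flip} of $e$ is defined as follows. If $e$ separates two different faces,
they form a $(2p-2)$-gon, and both ends of $e$ move to the next corner of this
polygon. If $e$ has an endpoint of degree one, its other end moves to the next
corner of the face containing it. In all other cases nothing happens. A flipped
root edge remains the root. The \emph{flip walk} on $\fM_n$ stays put with
probability $1/2$, and otherwise flips a uniform edge in a uniform direction.
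Flips in opposite directions undo each other, so the walk is reversible for the
uniform distribution.

Flip walks have been used since the 1980s to sample random surfaces
\cite{KKM85,CE05}. Their mixing times have been studied in several settings:
\begin{itemize}
\item For triangulations of a convex polygon the problem goes back to Aldous
\cite{Ald94}. Polynomial bounds were obtained in \cite{MRS,MT} and improved in
\cite{EF22,AFST26}.
\item For triangulations of the sphere ($p=3$, $g=0$), Budzinski \cite{Bud17}
proved that the mixing time is at least of order $n^{5/4}$. Whether it is
polynomial was left open.
\item For quadrangulations of the sphere ($p=4$, $g=0$), Caraceni \& Stauffer
\cite{CS20} bounded the relaxation time by $O(n^{11/2})$; see also \cite{Car20}.
Their argument needs a scheme which grows an exactly uniform map by local
insertions. They later built such schemes for planar $p$-angulations with $p$
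even and for simple triangulations \cite{CS23}.
\item In fixed positive genus, Gross \& \v Sarkovi\'c \cite{GS26} proved
polynomial mixing for a different chain, on gluings of a single polygon.
\end{itemize}
To our knowledge, no polynomial bound was available for the walk on $\fM_n$ for
any odd $p$, including the walk of \cite{Bud17}, or for any $g\ge1$. We prove
one for all $p$ and $g$, without using a growth scheme.

\subsection{A product formula for two-type trees}
Our starting point is an idea used by F\'eray \& Kortchemski \cite{FK18} for
random minimal factorizations of a cycle. They code their objects by trees with
black and white vertices and condition on the number of vertices of \emph{both}
colours. They then hide the white vertices, and the conditioned tree decouples
into two one-type pieces \cite[Section~3.2]{FK18}. They use this to find scaling
limits. We use it to bound a spectral gap.

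An \emph{alphabet} is a finite set $\fA$ of \emph{letters}. Each letter is black
or white and carries an ordered list of \emph{slots}, each of which is black or
white. Some letters without slots are declared to be \emph{leaves}, and all
other letters are \emph{nodes}. A \emph{tree} is built by putting a black letter
in an additional black \emph{root slot} and then filling every slot with a
letter of the same colour, using finitely many letters in all.

The \emph{content} $x=(x_a)_{a\in\fA}$ of a tree records how often each letter
is used. Write $N_\bullet(x)$ and $N_\circ(x)$ for the numbers of black and
white letters, and $j(x)$ for the number of white slots carried by black
letters. Let $\fX_m$ be the set of $x\in\Z_{\ge0}^{\fA}$ which have $m$ nodes,
have as many slots as letters in each colour (root slot included), and satisfy
$j(x)\ge1$. Let $\fT_m$ be the set of trees with $m$ nodes and at least one
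white letter. Their contents lie in $\fX_m$.

\begin{proposition}\label{prop:trees}
Fix an alphabet $\fA$.
\begin{enumerate}
\item[(i)] The number of trees with content $x\in\fX_m$ is
\begin{equation}\label{eq:product}
\frac{j(x)\,(N_\circ(x)-1)!\cdot(N_\bullet(x)-1)!}{\prod_{a}x_a!}.
\end{equation}
\item[(ii)] There are constants $K,C$ with the following property. Write
$t\sim t'$ if $t'$ is obtained from $t$ by deleting, adding, or changing the
slot of at most $K$ letters. Then, for $m\ge2$ and $f:\fT_m\to\mathbb R$,
\[
\min_{c\in\mathbb R}\sum_{t\in\fT_m}(f(t)-c)^2\le m^C\sum_{t\sim t'}(f(t)-f(t'))^2 .
\]
\end{enumerate}
\end{proposition}

A letter which changes its slot takes its descendants with it. Formulas such as
\eqref{eq:product} are well known; see Chaumont \& Liu \cite{CL16}, on which
\cite{FK18} also builds. The assertion we need is (ii), and it comes from the
decomposition behind the two factors in the numerator of \eqref{eq:product}.

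\subsection{Polynomial mixing of the flip walk}
The relaxation time is the inverse of the spectral gap. The mixing time is the
first time at which the total variation distance to the uniform distribution is
at most $1/4$ from every starting point.

\begin{theorem}\label{thm:main}
For every $p\ge3$ and $g\ge0$ there is a constant $C=C(p,g)$ such that, for all
sufficiently large $n$ with $pn$ even, the flip walk on $\fM_n$ is irreducible,
and its relaxation time and mixing time are at most $n^{C}$.
\end{theorem}

\head{Strategy of the proof.}
Proposition~\ref{prop:trees} is proved in Section~\ref{sec:trees}. We then pass
to dual maps, whose vertices have degree $p$. In Section~\ref{sec:flips} we show
that flips can set aside a bounded number of vertices, and that these spare
vertices allow flips to imitate moves on maps with a few vertices of other
degrees.

In Section~\ref{sec:blossom} we code maps by blossoming trees. Two types appear
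for every $p$. For odd $p$ they are the two kinds of subtrees in the bijection
of Bouttier, Di Francesco \& Guitter \cite{BDG02}. For even $p$ they record the
bipartition, which our moves have to respect. Regrafting one subtree may rewire
an unbounded number of edges of the map. We therefore do it gradually, through
blossoming trees with a bounded number of defects. Such a tree is determined by
its map up to polynomially many choices, and this controls the congestion.

\head{Perspective.}
We do not compute $C(p,g)$, and the proof is wasteful. In particular, for planar
quadrangulations we do not improve on the exponent of \cite{CS20}. The walk
restricted to simple triangulations, and the walk on non-bipartite maps for even
$p$ and $g\ge1$, are not covered.

\head{Notation.}
Constants may depend on $p$, $g$, the alphabet and previously fixed constants,
but not on the size of the objects. The size is called $n$ or $m$, and in the
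end $n-m$ will be a constant. \emph{Bounded} means at most a constant, and
\emph{polynomial} means at most a constant power of the size. We write
$A\lesssim B$ if $A$ is at most a polynomial multiple of $B$. For a function $f$
on the vertices of a finite graph, set
\[
V(f)=\min_{c}\sum_x(f(x)-c)^2,\qquad D(f)=\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2 .
\]
A graph (more precisely, a family of graphs) is \emph{rapid} if
$V(f)\lesssim D(f)$ uniformly in $f$. Thus Proposition~\ref{prop:trees}\,(ii)
says that $\fT_m$ is rapid.

\section{Two-type trees with prescribed content}\label{sec:trees}

\begin{table}[htbp]\caption{Notation used in Section~\ref{sec:trees}.}
\begin{tabular}{lp{0.72\linewidth}}\toprule
$\fT_m$, $\fX_m$ & Trees with $m$ nodes and a white letter, and their contents.\\
$N_\bullet$, $N_\circ$ & Numbers of black and of white letters.\\
$j$ & Number of white slots carried by black letters.\\
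$V(f)$, $D(f)$ & Unnormalized variance and Dirichlet sum.\\ \bottomrule
\end{tabular}\end{table}

We treat in turn trees with one type, trees with two types and a fixed content,
and changes of content. Only nodes carry slots, so every $x\in\fX_m$ has $O(m)$
letters.

\subsection{A decomposition lemma}
The following is a crude form of the decomposition method for Markov chains
(see \cite{JSTV04}). It loses a polynomial factor, and we apply it a bounded
number of times.

\begin{lemma}\label{lem:fibre}
Let $G$ and $Z$ be graphs, $G$ having polynomial degrees. Let $\pi:G\to Z$ be a
surjection between their vertex sets, with fibres $G_z$.
\begin{enumerate}
\item[(i)] Assume that the fibres induce rapid graphs and that, whenever
$z\sim z'$, every vertex of $G_z$ has a neighbour in $G_{z'}$. If $F(z)$ is the
mean of $f$ on $G_z$, then
\begin{equation}\label{eq:fibre}
\sum_{x}\big(f(x)-F(\pi x)\big)^2+\sum_z\sum_{z'\sim z}|G_z|\,\big(F(z)-F(z')\big)^2\lesssim D(f).
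\end{equation}
If moreover the fibres have equal sizes and $Z$ is rapid, then $G$ is rapid.
\item[(ii)] If $G$ is rapid, the fibres have equal sizes, and $\pi$ sends
neighbours to equal or neighbouring vertices, then $Z$ is rapid.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sum in \eqref{eq:fibre} is $\lesssim D(f)$ because the fibres are
rapid. For $x\in G_z$ and $z'\sim z$, pick a neighbour $y\in G_{z'}$ of $x$.
Then
\[
(F(z)-F(z'))^2\le3(F(z)-f(x))^2+3(f(x)-f(y))^2+3(f(y)-F(z'))^2 .
\]
Sum over $x$ and $z'$. Each oriented edge $(x,y)$ is used at most once, so each
vertex appears polynomially often, and \eqref{eq:fibre} follows. If the fibres
have size $s$, then $V(f)$ equals the first sum plus $sV(F)$, which gives the
last claim of (i). For (ii), if $f$ is defined on $Z$, then
$V(f\circ\pi)=sV(f)$ and $D(f\circ\pi)\lesssim sD(f)$.
\end{proof}

We also use the fact that the Cayley graph of the symmetric group on $N$ points
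generated by all transpositions is rapid. Indeed, the smallest nonzero
eigenvalue of its Laplacian is $N$ \cite{DS81}.

\subsection{One type}
Consider $N=O(m)$ distinguishable \emph{items} and $N$ distinguishable slots. Of
these, $j\ge1$ are \emph{external}, and each of the others is owned by an item.
An item may own any number of slots. An \emph{assembly} is a bijection from
items to slots such that the relation ``sits in a slot owned by'' has no cycle.
Two assemblies are neighbours if at most $8$ items sit in different slots.

\begin{lemma}\label{lem:one}
There are $j\,(N-1)!$ assemblies, and they form a rapid graph.
\end{lemma}

\begin{proof}
We use the line-breaking code of Foata \& Fuchs \cite{FF70,ABDMM23}. Call an
item \emph{terminal} if it owns no slot, and fix an ordering $\tau$ of the
terminal items. Given an assembly, list the slots on the path from an external
slot down to the first terminal item, then the new slots on the path to the
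second one, and so on. This gives an ordering
$\sigma=(\sigma_1,\dots,\sigma_N)$ of all slots, with $\sigma_1$ external.
Conversely, given such an ordering, put each non-terminal item in the slot which
immediately precedes the first of its own slots. Then put the terminal items in
the remaining slots, in the order $\tau$. These constructions are inverse to
each other, which gives the count.

Let $Z$ be the graph of these orderings $\sigma$, neighbours differing by a
transposition. It is rapid by Lemma~\ref{lem:fibre}\,(i), applied to the map
$\sigma\mapsto\sigma_1$ onto the complete graph on the external slots.

Now let $G$ be the set of pairs $(\sigma,\tau)$. Two pairs are neighbours if
their orderings $\sigma$ are equal or neighbours and their assemblies are equal
or neighbours. Degrees are polynomial, since $\sigma$ and the assembly determine
$\tau$. For fixed $\sigma$, a transposition in $\tau$ moves two items, so the
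fibres of $G\to Z$ are rapid. Suppose that $\sigma_a$ and $\sigma_b$ are
exchanged. Among non-terminal items, only the owners of
$\sigma_a,\sigma_{a+1},\sigma_b,\sigma_{b+1}$ can move. We may then choose the
new $\tau$ so that at most four terminal items move. By
Lemma~\ref{lem:fibre}\,(i), $G$ is rapid. Every assembly comes from exactly one
pair for each $\tau$, so Lemma~\ref{lem:fibre}\,(ii) concludes.
\end{proof}

\subsection{Two types}
Fix $x\in\fX_m$ and make the letters distinguishable by labelling them. A
\emph{filling} is a colour-preserving bijection from letters to slots, root slot
included. Every letter except the one in the root slot then has a parent. The
cycles of the parent relation are disjoint, and the filling is a labelled tree
exactly when there is none.

\begin{lemma}\label{lem:repair}
A filling with $c$ cycles can be turned into a tree by moving $O(c)$ letters. If
no cycle is entirely white, only black letters need to move.
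\end{lemma}

\begin{proof}
If a cycle is entirely white, exchange one of its letters with a white letter
whose parent is black; one exists because $j(x)\ge1$. This destroys the cycle
and creates at most two others, each containing a black letter. When no white
cycle is left, exchange a black letter of a cycle with the letter in the root
slot. This destroys the cycle and creates none.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
\emph{Step 1: fixed content.} In a labelled tree with content $x$, the white
letters form an assembly in the white slots, the $j(x)$ slots carried by black
letters being external. Given this white assembly, hide the white letters. That
is, merge each black letter and the white subtrees attached to it into one item,
which owns all their black slots. The tree is then the same thing as an assembly
of these $N_\bullet(x)$ items, with the root slot as the only external slot. By
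Lemma~\ref{lem:one} there are $(N_\bullet(x)-1)!$ of them, \emph{whatever the
white assembly is}. Each tree has $\prod_ax_a!$ labellings, and (i) follows.

Apply Lemma~\ref{lem:fibre}\,(i) to the map sending a labelled tree to its white
assembly. The fibres have equal sizes, and both the fibres and the base are
rapid by Lemma~\ref{lem:one}. Take a tree and replace its white assembly by a
neighbouring one, keeping the black letters in their slots. Every cycle of the
resulting filling contains a letter that has moved, and none is entirely white.
By Lemma~\ref{lem:repair}, moving a bounded number of black letters gives a tree
in the neighbouring fibre. Hence, for $K$ large enough, the labelled trees with
content $x$ form a rapid graph. By Lemma~\ref{lem:fibre}\,(ii), so does the set
$\fT(x)$ of unlabelled trees with content $x$.

\emph{Step 2: neighbouring contents.} Call two elements of $\fX_m$ neighbours if
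their distance is at most a constant $R$, chosen in Step~3. Let $x\sim x'$ and
$t\in\fT(x)$. Delete and add a bounded number of letters so that the content
becomes $x'$. Since $x'\in\fX_m$, in each colour there are as many unplaced
letters as empty slots. Match them arbitrarily and apply Lemma~\ref{lem:repair}.
For $K$ large enough, this gives a neighbour of $t$ in $\fT(x')$. So
\eqref{eq:fibre} holds for the content map $\fT_m\to\fX_m$.

\emph{Step 3: paths of contents.} By \eqref{eq:product} and Stirling's formula,
$\log|\fT(x)|=H(x)+O(\log m)$, where
\[
H(x)=\sum_{a\text{ black}}x_a\log\frac{N_\bullet(x)}{x_a}
+\sum_{a\text{ white}}x_a\log\frac{N_\circ(x)}{x_a}.
\]
The function $H$ is concave on $\mathbb R_{\ge0}^{\fA}$. On vectors of size
$O(m)$, it changes by $O(\log m)$ over bounded distances.

Let $y\in\fX_m$ maximize $|\fT(y)|$, and let $x\in\fX_m$. Regard $j$ as an
additional coordinate. Then $y-x$ lies in the lattice $\Lambda$ of integer
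solutions of a homogeneous linear system which does not depend on $m$. In each
closed orthant, order vectors by the absolute values of their coordinates. By
Dickson's lemma, $\Lambda\setminus\{0\}$ has finitely many minimal elements
there, and every element of $\Lambda$ in the orthant is a sum of them (this is
Graver's argument \cite{Gra75}). Write $y-x=\sum_\gamma\lambda_\gamma\gamma$
accordingly, with integers $\lambda_\gamma\ge0$, and consider the points
\[
z_s=x+\sum_\gamma\lfloor s\lambda_\gamma\rfloor\gamma,\qquad 0\le s\le1 .
\]
Each coordinate of $z_s$, including $j$, lies between those of $x$ and $y$, so
$z_s\in\fX_m$. If $R$ is a large enough constant, these points form a path of
length $O(m)$ from $x$ to $y$. The path stays at bounded distance from the
segment $[x,y]$, so $|\fT(x)|\lesssim|\fT(z_s)|$ by concavity. The
Cauchy--Schwarz inequality and \eqref{eq:fibre} give
\[
|\fT(x)|\,(F(x)-F(y))^2\lesssim\sum_z\sum_{z'\sim z}|\fT(z)|\,(F(z)-F(z'))^2\lesssim D(f).
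\]
Sum over the polynomially many $x\in\fX_m$ and add the first sum of
\eqref{eq:fibre}. We obtain $\sum_t(f(t)-F(y))^2\lesssim D(f)$, which is (ii).
\end{proof}

\section{Flips and local modifications of maps}\label{sec:flips}

\begin{table}[htbp]\caption{Notation used in Section~\ref{sec:flips}.}
\begin{tabular}{lp{0.72\linewidth}}\toprule
$\fF_n$ & The flip graph of unrooted $p$-valent maps with $n$ vertices.\\
$\fN_{m,K}$ & A graph of maps with about $m$ vertices, few of degree $\ne p$.\\
$\cR(N)$ & A realization of the map $N$ in $\fF_n$.\\ \bottomrule
\end{tabular}\end{table}

\subsection{Dual maps and families of paths}
From now on we work with dual maps. A map is a connected graph with a cyclic
order of the half-edges around each vertex, and a \emph{corner} lies between two
consecutive half-edges. A face is traced by going from the corner before a
half-edge $h$ to the corner after the other half $h'$ of its edge. A loop is
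\emph{trivial} if its halves are consecutive. \emph{Splitting} a vertex is the
inverse of contracting an edge which is not a loop.

The dual of a $p$-angulation is $p$-valent. To flip an edge which is not a loop,
we contract it and split the new vertex into two blocks of $p-1$ consecutive
half-edges, shifted by one step from the original blocks. To flip a trivial
loop, we move it past the next or the previous half-edge.

When $p$ is even, bipartiteness becomes the existence of a \emph{colouring} of
the half-edges in black and white, alternating around each vertex, in which the
two halves of each edge differ. Colourability is preserved by contractions, by
splittings into vertices of even degree, and by inserting or deleting trivial
loops. In particular it is preserved by flips.

Let $\fF_n$ be the set of unrooted $p$-valent maps of genus $g$ with $n$
vertices, colourable if $p$ is even. We view $\fF_n$ and $\fM_n$ as graphs whose
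edges are flips.

We compare Dirichlet sums by means of paths, as in \cite{DSC93}. A family of
paths in a graph is \emph{tame} if the paths have polynomial length and every
vertex lies on polynomially many of them. A map $\phi:G\to H$ between vertex
sets is a \emph{simulation} if there is a tame family of paths in $H$ joining
$\phi(x)$ to $\phi(y)$, indexed by the pairs $(x,y)$ with $x=y$ or $x\sim y$.
Replacing each step of a path by the corresponding path of $H$ turns tame
families into tame families. In particular, simulations can be composed.

\begin{lemma}\label{lem:compare}
Let $G$ be rapid and let $\phi:G\to H$ be a simulation. If there is a tame
family of paths joining each vertex of $H$ to $\phi(G)$, then $H$ is rapid.
\end{lemma}

\begin{proof}
For a tame family with endpoints $(a_i,b_i)$, the Cauchy--Schwarz inequality
gives $\sum_i(f(a_i)-f(b_i))^2\lesssim D(f)$. Hence
$V(f\circ\phi)\lesssim D(f\circ\phi)\lesssim D(f)$. Let the path starting from
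$a\in H$ end at $\phi(x_a)$. By tameness, $a\mapsto x_a$ has fibres of
polynomial size. If $c$ is the mean of $f\circ\phi$, then
\[
\sum_a(f(a)-c)^2\le2\sum_a\big(f(a)-f(\phi(x_a))\big)^2
+2\sum_a\big(f(\phi(x_a))-c\big)^2\lesssim D(f).\qedhere
\]
\end{proof}

All maps below have bounded degrees. Two maps are \emph{$K$-close} if they
become isomorphic after removing at most $K$ vertices from each. Here the
half-edges which led to removed vertices are left dangling, and roots are
ignored. We say \emph{close} if $K$ is bounded. Only polynomially many maps are
close to a given one. Indeed, there are polynomially many choices for the
removed vertices, and then boundedly many ways to attach new ones.

A path is \emph{local} if it has polynomial length and all its maps are close to
the first one. \emph{A family of local paths, with polynomially many starting
from each map, is therefore tame.}

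\subsection{Patches}
A \emph{patch} is a connected $p$-valent map drawn in a disc, with $d\ge1$
dangling half-edges, or \emph{legs}, ending at fixed points of the boundary. If
it has $k$ vertices, contracting a spanning tree gives one vertex with
$k(p-2)+2$ half-edges. These are the legs and the ends of loops which enclose no
leg. Reversing this construction shows that a patch with $k\ge1$ vertices and
$d$ legs exists if and only if
\begin{equation}\label{eq:exist}
k(p-2)+2-d\quad\text{is even and nonnegative.}
\end{equation}

\begin{lemma}\label{lem:patch}
Two patches with the same legs and the same number of vertices are connected by
flips of their edges.
\end{lemma}

\begin{proof}
Suppose first that the patch is a tree, that is, the dual of a dissection of a
polygon into $p$-gons. Fix a vertex $v$ of the polygon. Unless all diagonals
contain $v$, some diagonal not containing $v$ bounds a face containing $v$.
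Repeated flips turn it into a diagonal containing $v$. So every dissection is
connected to the fan at $v$.

In general, choose a spanning tree. By the first case, up to flips the patch
depends only on the cyclic word of legs and loop ends around the contracted
tree. We claim that a trivial loop $\ell\ell'$ of this word can be moved past
the next half-edge $h$. If $p\ge4$, choose a tree in which $\ell,\ell',h$ are
consecutive at one vertex, and flip the loop. If $p=3$ and $k=1$ there is
nothing to prove. If $p=3$ and $k\ge2$, choose a tree in which $\ell',h$ lie on
one vertex and $\ell$ lies on its neighbour. These two vertices are joined by a
tree edge and by $\ell\ell'$. Exchanging the roles of these two edges gives a
word in which the trivial loop follows $h$.

By moving innermost loops one at a time, we reach the word in which all loops
are trivial and directly follow the first leg.
\end{proof}

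The next lemma allows us to forget the root.

\begin{lemma}\label{lem:root}
If $\fF_n$ is rapid, then so is $\fM_n$.
\end{lemma}

\begin{proof}
It is enough to join any two rootings of the same map by a local path. Indeed,
choosing a root for each map is then a simulation $\fF_n\to\fM_n$ to which
Lemma~\ref{lem:compare} applies. Assume $n\ge3$.

Flipping a non-loop edge $p-1$ times in the same direction restores the map and
reverses the edge. Next, let $e,e'$ form a path on three distinct vertices. This
path is a patch with $3p-4$ legs, and each end vertex carries a block of $p-1$
consecutive legs. Flipping $e$ or $e'$ advances the corresponding block by one
step, provided the next leg is not in the other block. Since $p-2\ge1$ legs lie
in neither block, we can advance the blocks until each occupies the initial
position of the other. The map is then restored, with $e$ and $e'$ exchanged.
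Any two non-loop edges are linked by a chain of such pairs, so the root can be
moved between them.

Finally, suppose that the root is a loop, and let $e$ be a non-loop edge at its
vertex. Flip $e$ until the two ends of the root lie on different vertices, move
the root to $e$, and undo the flips of $e$. All the maps used are a bounded
number of flips away from the original one.
\end{proof}

\subsection{Maps with a few vertices of other degrees}
A \emph{realization} of a map $N$ is an element of $\fF_n$ obtained by replacing
a bounded number of vertices of $N$ by patches of bounded size. The other
vertices count as patches with one vertex. If $N'$ is obtained from $N$ by
contracting an edge or deleting a trivial loop, then every realization of $N$ is
a realization of $N'$.

Let $\fN_{m,K}$ be the set of maps of genus $g$, colourable if $p$ is even,
which have between $m-K$ and $m+K$ vertices, all degrees at most $K$, and at
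most $K$ vertices of degree different from $p$. Two of them are neighbours if
they differ by the contraction of an edge or the deletion of a trivial loop.

\begin{lemma}\label{lem:realize}\leavevmode
\begin{enumerate}
\item[(i)] Two realizations of the same map are joined by a local path in $\fF_n$.
\item[(ii)] Let $r\ge K+K^2$ be a constant. For $n$ large with $pn$ even, every
$N\in\fN_{n-r,K}$ has a realization $\cR(N)$, and $\cR$ is a simulation.
\end{enumerate}
\end{lemma}

\begin{proof}
If corresponding patches have equal sizes, (i) follows from
Lemma~\ref{lem:patch}. In general, by \eqref{eq:exist}, their sizes differ by
multiples of $\delta$, where $\delta=2$ for odd $p$ and $\delta=1$ for even $p$.
Two patches joined along one edge form a patch. So Lemma~\ref{lem:patch}
transfers $\delta$ vertices from a patch to an adjacent one, as long as
\eqref{eq:exist} remains true. In this way we carry $\delta$ vertices along a
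simple path, from a patch which is too large to one which is too small. The
intermediate patches recover their sizes as we go. A bounded number of such
trips proves (i). (Carrying a small piece across the map by flips is also a step
in \cite{CS20}.)

For (ii), give size $d$ to each vertex of degree $d\ne p$. This satisfies
\eqref{eq:exist}, because $d$ is even when $p$ is. The total size is at most
$n$. For odd $p$ it has the parity of the sum of the degrees, so it is even,
like $n$. We add the missing vertices to one patch. Neighbours in $\fN_{n-r,K}$
have a common realization, so (i) joins their images by a local path. Since
$\cR(N)$ is close to $N$, these paths form a tame family.
\end{proof}

Let a corner $c$ and a side of an edge $e$ belong to the same face.
\emph{Pinching} $e$ to $c$ means adding a vertex in the middle of $e$ and
identifying it, across the face, with the vertex of $c$. The face may be long,
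so pinching does not take place within a patch of bounded size.

We shall also \emph{slide} a block of consecutive half-edges along an edge
$\{h,h'\}$ disjoint from it, from just before $h$ to just after $h'$. If the
edge is not a loop, this is a contraction followed by a splitting. If it is a
loop, we subdivide it, slide twice, and contract.

\begin{lemma}\label{lem:pinch}
For every $K$ there is $K'$ such that each $N\in\fN_{m,K}$ is joined to each of
its pinchings by a local path in $\fN_{m,K'}$.
\end{lemma}

\begin{proof}
Subdivide $e$ by a vertex $w$ and insert two nested loops in $c$. Slide the last
two of their four ends, as a block, along the face until they reach $w$. Now $c$
and $w$ are joined by two parallel edges. Contract one of them and delete the
other, which has become a trivial loop. If $p$ is even, all degrees stay even.
\end{proof}

\subsection{Setting vertices aside}
To use Lemma~\ref{lem:realize}\,(ii), we must first produce the $r$ spare
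vertices by flips alone. We use a standard fact. Let $M$ be a map of genus $g$,
and cut in the middle each edge crossed by a given spanning tree of its dual.
The result is a one-face map of genus $g$ with dangling half-edges, which we
call \emph{stems}. Its \emph{contour} runs along edges and steps over stems. It
visits the faces of $M$ in the order of a tour around the dual tree.

\begin{lemma}\label{lem:spare}
Let $r\ge2$ be an even constant. For $n$ large, every $M\in\fF_n$ is joined by a
local path to a realization of an element of $\fF_{n-r}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a vertex whose corners lie in distinct faces.} Cut $M$ along a
dual spanning tree as above, and set $L=r(p-2)+1$. A spanning tree of the
one-face map has degrees at most $p$. It can therefore be partitioned into
subtrees with between $2L$ and $2pL$ vertices. If there are $q$ subtrees, they
have in total $2(q-1)+4g$ legs which are not stems. This is less than $3q$ for
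$n$ large, so some subtree has at most two such legs. It has at least $2L+2$
legs, hence $L$ consecutive stems.

By Lemma~\ref{lem:patch}, we can rearrange this subtree so that these $L$ stems
lie on a tree with $r$ vertices, attached to the rest by one edge. Contract this
tree to a vertex $u$, of even degree $L+1$. The faces at the corners of $u$ form
a walk in the dual tree. An immediate return of this walk corresponds to a
trivial loop at $u$, which we delete. When no such return is left, the walk is
self-avoiding. So our current map is a realization of a map $N$ in which $u$ has
even degree $d\ge2$, its corners lie in distinct faces, and all other vertices
have degree $p$. The patch of $u$ has $r$ vertices.

\emph{Step 2: lowering its degree.} Suppose $d\ge4$. Detach two consecutive
half-edges from $u$ and fuse their edges into a single edge $e$. The corners on
either side merge into a corner $c$, and two distinct faces merge into one. The
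result is thus a map $N'$ of genus $g$, in which the corners of $u$ still lie in
distinct faces. The map $N$ is obtained from $N'$ by pinching $e$ to $c$.

Let $e=e_0,e_1,\dots,e_s$ be the successive sides of this face from $e$ to $c$,
and let $N_i$ be obtained from $N'$ by pinching $e_i$ to $c$. The vertex $v$
between $e_i$ and $e_{i+1}$ is not $u$, since $c$ is the only corner of $u$ in
the face. Contract in $N_i$ the half of $e_i$ which ends at this corner of $v$,
and in $N_{i+1}$ the half of $e_{i+1}$ which starts there. Both contractions
give the same map. By Lemma~\ref{lem:patch}, a bounded number of flips leads
from a realization of $N_i$ to one of $N_{i+1}$, with $r$ vertices in the patch
of $u$. Finally, $N_s$ has a trivial loop whose deletion gives $N'$. All the
$N_i$ are close to $N$.

After a bounded number of repetitions, $u$ has degree $2$. Contracting one of
its edges gives an element of $\fF_{n-r}$.
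\end{proof}

\section{Flips and blossoming maps}\label{sec:blossom}

\begin{table}[htbp]\caption{Notation used in Section~\ref{sec:blossom}.}
\begin{tabular}{lp{0.72\linewidth}}\toprule
$\fB_{m,K}$ & Blossoming maps with about $m$ vertices, few of them irregular.\\
$\cC(B)$ & The closure of the blossoming map $B$.\\
$B_M$ & The opening of the $p$-valent map $M$.\\
$\cB(t)$ & The blossoming map built from the two-type tree $t$.\\ \bottomrule
\end{tabular}\end{table}

We first relate maps to blossoming maps, and blossoming maps to two-type trees.
We then state the surgery result, deduce Theorem~\ref{thm:main} from it, and
prove it last.

\subsection{Closure and opening}
A \emph{blossoming map} is a one-face map of genus $g$ with oriented edges and
with stems. Each stem is a \emph{bud} or a \emph{leaf}, and the two kinds are
equal in number. When $p$ is even, a colouring of the half-edges, stems
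included, is part of the data. A vertex $v$ is \emph{regular} if it has degree
$p$, stems included, and
\begin{equation}\label{eq:regular}
\operatorname{out}(v)+2\operatorname{bud}(v)=p-1,
\end{equation}
where $\operatorname{out}(v)$ counts its outgoing edges and
$\operatorname{bud}(v)$ its buds.

Let $\fB_{m,K}$ be the set of blossoming maps with between $m-K$ and $m+K$
vertices, all degrees at most $K$, and at most $K$ irregular vertices. Two of
them are neighbours if one is obtained from the other by contracting an edge, or
by deleting a bud and a leaf which are consecutive around a vertex, in either
order. The remaining half-edges keep their orientations and colours. Closeness
and local paths are defined as before, the isomorphism now having to preserve
buds, leaves, orientations and colours.

The \emph{closure} $\cC(B)$ is obtained by reading buds as opening brackets and
leaves as closing brackets, cyclically along the contour, and joining matched
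stems. It is a map of genus $g$, in which we forget orientations and colours.
For even $p$, successive stems along the contour have opposite colours. So do
matched stems, and $\cC(B)$ is colourable.

Blossoming trees were introduced by Schaeffer \cite{Sch97}. They were extended
to arbitrary degrees in \cite{BDG02} and to higher genus by Lepoutre
\cite{Lep19}. The next proof adapts to the presence of defects the usual
arguments on minimal orientations \cite{Fel04,Ber07,AP15}.

\begin{lemma}\label{lem:open}\leavevmode
\begin{enumerate}
\item[(i)] A given map is the closure of only polynomially many elements of
$\fB_{m,K}$.
\item[(ii)] Every $M\in\fF_m$ is the closure of a blossoming map $B_M$ in which
all vertices but at most $2g+1$ are regular and, if $p$ is even, have exactly
one outgoing edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a blossoming map with closure $M$. Start the contour at a corner $o$
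from which every bud is met before the leaf matched to it. Every edge of $B$ has
a \emph{first half}, from which the contour first runs along it, and a
\emph{second half}. Define a charge $c$ on the half-edges of $M$, with opposite
values on the two halves of each edge, by
\begin{equation}\label{eq:charge}
c=1\text{ on buds},\qquad c=0\text{ on outgoing first halves},\qquad
c=-1\text{ on incoming first halves}.
\end{equation}
Thus $c=1$ on outgoing second halves and $c=0$ on incoming ones. If $v$ has
degree $p$ and carries exactly one second half, then
\begin{equation}\label{eq:sum}
\sum_{h\text{ at }v}c(h)=\operatorname{out}(v)+2\operatorname{bud}(v)-(p-1).
\end{equation}
Every vertex other than that of $o$ carries a second half, through which it is
first reached. The number of edges of $B$ exceeds its number of vertices by
$2g-1$. So all vertices but at most $2g+1$ carry exactly one second half.

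(i) The triple $(M,o,c)$ determines $B$, up to two choices for the colouring.
Indeed, follow the contour from $o$. When an edge of $M$ is met for the first
time, at its half $h$, it is cut if and only if $c(h)=1$. Otherwise $c(h)$ gives
its orientation.

View $h$ as the dual edge from the face before $h$ to the face after $h$. Fix
$2g$ simple cycles of the dual of $M$ which generate the homology of the
surface. Record $o$, the sums of $c$ at the vertices, and the sums of $c$ along
these cycles. By \eqref{eq:regular} and \eqref{eq:sum}, only boundedly many
vertex sums are nonzero, so there are polynomially many records.

Suppose that $B$ and $B'$ give the same record. Then $c-c'$ sums to zero along
every closed dual walk. Hence there is a function $\varphi$ on faces, vanishing
on the face of $o$, such that
\[
c(h)-c'(h)=\varphi(\text{face after }h)-\varphi(\text{face before }h).
\]
The contour of $B$ first enters each other face by stepping over a bud $h$,
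where $c(h)=1\ge c'(h)$. By induction, $\varphi\ge0$. By symmetry
$\varphi\le0$, and so $c=c'$.

(ii) Fix a corner $o$ of $M$, and let $d$ be the dual distance to its face. Set
\[
c(h)=d(\text{face after }h)-d(\text{face before }h)\in\{-1,0,1\}.
\]
All vertex sums of $c$ vanish. Explore the dual depth first, starting from $o$.
In each face, examine the sides in contour order from the point of entry, and
cross a side only if it leads to an unvisited face with larger $d$. By induction
on $d$, every face is reached. Cut the crossed edges, and declare the half
examined first to be a bud. We obtain a one-face map with closure $M$, whose
contour examines half-edges in the same order as the exploration.

Let $h$ be a half of an uncut edge with $c(h)=1$. When $h$ is examined, the face
after $h$ has already been visited. Its value of $d$ exceeds those on the
current branch of the search, so its exploration is complete. Hence $h$ is a
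second half. All first halves therefore have $c\le0$, and we orient the edges so
that \eqref{eq:charge} holds. By \eqref{eq:sum}, every vertex with exactly one
second half is regular. If $p$ is even, the dual is bipartite, so $c$ never
vanishes and the outgoing halves are exactly the second halves. In that case we
also give $B_M$ a colouring of $M$.
\end{proof}

\begin{corollary}\label{cor:closure}
For every $K$ there is $K'$ such that $\cC:\fB_{m,K}\to\fN_{m,K'}$ is a
simulation.
\end{corollary}

\begin{proof}
Contraction commutes with closure. Suppose that $B'$ is obtained from $B$ by
deleting a consecutive bud and leaf. If they are matched together, this deletes
a trivial loop of $\cC(B)$. Otherwise the leaf comes first, their two partners
are matched together in $B'$, and the rest of the matching is unchanged. Then
$\cC(B)$ is a pinching of $\cC(B')$, and Lemma~\ref{lem:pinch} applies. In all
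cases the closures are joined by a local path. Degrees in $\fB_{m,K}$ are
polynomial, so by Lemma~\ref{lem:open}\,(i) polynomially many of these paths
start from each map.
\end{proof}

\subsection{Coding by two-type trees}
We now choose the alphabet. A node is a vertex with $p$ half-edges, consisting
of an oriented \emph{plug}, some buds, and some oriented slots, such that
\eqref{eq:regular} holds. Putting a node in a slot means joining its plug to the
slot. Putting a leaf in a slot means turning the slot into a leaf stem.
\begin{itemize}
\item If $p$ is odd, incoming slots are black and outgoing slots are white. A
node is black if its plug is outgoing, and white otherwise. There is one leaf
letter, and it is black.
\item If $p$ is even, the plug is outgoing and all slots are incoming. The
half-edges of a node are coloured alternately, and the node has the colour
opposite to that of its plug. There is one leaf letter of each colour.
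\end{itemize}
Leaves only replace incoming slots, so all nodes of a tree are regular. Summing
\eqref{eq:regular} over a tree with $k$ nodes shows that it has $(p-2)k/2$ buds.
It has $(p-2)k+1$ stems, hence one more leaf than buds. In particular $pk$ is
even.

Fix a vertex carrying $g$ successive pairs of interlaced loops, one incoming
black slot, and some stems, with one more bud than leaves. For odd $p$, a single
bud will do. For even $p$, give opposite colours to the ends of each loop and
put a stem between any two consecutive half-edges of the same colour; the number
of stems is then odd, as required. Using the slot of this vertex as root slot
turns a tree $t$ into a blossoming map $\cB(t)$. The fibres of $\cB$ have
polynomial size, and if $t\sim t'$ then $\cB(t)$ and $\cB(t')$ are close.

\begin{lemma}\label{lem:totree}
There is an even constant $K_0$ such that, for every $M\in\fF_m$, the opening
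$B_M$ is close to $\cB(t)$ for some $t\in\fT_{m+K_0}$.
\end{lemma}

\begin{proof}
Remove from $B_M$ a nonempty bounded set of vertices which contains the
exceptions of Lemma~\ref{lem:open}\,(ii) and meets every cycle. We are left with
a bounded number of trees made of regular vertices. Each of them can be read as
a tree of letters, of either colour, with a bounded number of empty slots. For
odd $p$, any dangling half of an edge can serve as its plug. For even $p$, every
vertex has one outgoing edge, so exactly one dangling half is outgoing and all
edges point towards it.

Suppose that $p$ is odd. There is a black node with exactly one white slot, and
a white node with no white slot. Both have $(p-1)/2\ge1$ black slots. With these
two nodes we can build a bounded partial tree with a black root, a white letter,
and enough empty slots of each colour to receive all our pieces. With leaves and
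the white node we can then fill the remaining slots. Moreover, replacing a leaf
by a tree made of one node of each kind adds two nodes.

If $p$ is even, there are nodes of each colour with slots of both colours, and
leaves of both colours. So the same construction works, and nodes can be added
one at a time. In both cases we obtain a tree with at most $m+K_0$ nodes, for an
even constant $K_0$, and we enlarge it to exactly $m+K_0$ nodes. For odd $p$
this is possible because both numbers of nodes are even.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The last ingredient says that every bounded cut-and-paste operation can be
broken into elementary moves.

\begin{proposition}\label{prop:surgery}
For every $K$ there is $K'$ such that, for $m$ large, any two $K$-close elements
of $\fB_{m,K}$ are joined by a local path in $\fB_{m,K'}$.
\end{proposition}

The closures of the blossoming maps on such a path need not be close to each
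other. This is why Lemma~\ref{lem:open}\,(i) is needed. We postpone the proof of
the proposition and first complete the argument.

\begin{proof}[Proof of Theorem~\ref{thm:main} using Proposition~\ref{prop:surgery}]
By Proposition~\ref{prop:surgery} and Lemma~\ref{lem:totree}, there is a
constant $K_1$ such that two things hold for all large $m$ with $pm$ even.
First, $\cB:\fT_{m+K_0}\to\fB_{m,K_1}$ is a simulation. Second, each $B_M$ with
$M\in\fF_m$ is joined to the image of $\cB$ by a local path in $\fB_{m,K_1}$.
These paths start at distinct points, so they form a tame family.

Let $K_2$ be given by Corollary~\ref{cor:closure} for $K_1$. None of these
constants depends on $m$. Now fix an even $r\ge K_2+K_2^2$ and take $m=n-r$.
With Lemma~\ref{lem:realize}\,(ii) we get three simulations
\[
\fT_{m+K_0}\xrightarrow{\ \cB\ }\fB_{m,K_1}\xrightarrow{\ \cC\ }\fN_{m,K_2}
\xrightarrow{\ \cR\ }\fF_n ,
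\]
whose composition we call $\Phi$. Since $\cC(B_M)=M$, the above tame family
yields a tame family in $\fF_n$ joining each $\cR(M)$, $M\in\fF_m$, to the image
of $\Phi$. By Lemmas~\ref{lem:spare} and~\ref{lem:realize}\,(i), every element
of $\fF_n$ is joined to some $\cR(M)$ by a local path. Each $M$ is used
polynomially often, so the concatenated paths are again tame.

By Proposition~\ref{prop:trees}\,(ii) and Lemma~\ref{lem:compare}, $\fF_n$ is
rapid. By Lemma~\ref{lem:root}, so is $\fM_n$; in particular it is connected.
Each flip has probability at least $1/(2pn)$, so the relaxation time is
polynomial. For a lazy reversible chain with uniform stationary distribution on
$\fM_n$, the mixing time is at most the relaxation time multiplied by
$\log(4|\fM_n|)$, rounded up \cite[Chapter~12]{LP17}. Since
$|\fM_n|\le(pn)!$, it is polynomial too.
\end{proof}

\subsection{Proof of the surgery result}

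\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
We describe two operations, each of which is a local path. We then use them a
bounded number of times to bring both maps to a common form. The \emph{skeleton}
of a blossoming map is what remains when its stems are erased, orientations and
colours being kept. A slide restores the orientation of the edge used. For even
$p$ we only slide blocks of two half-edges, so that colours are preserved.

\emph{Step 1: changing stems.} Two consecutive stems at a vertex can be swapped:
if they are of different kinds, delete them and reinsert them in the other
order. By swaps and slides, a pair of consecutive stems can be carried along the
contour to any corner. Every vertex is restored once the pair has passed, so
this is a local path. If $p$ is odd, a single stem can be carried in the same
way.

Consequently, any bud $b$ and any leaf $\ell$ can trade places. Create two buds
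and two leaves at some vertex. Carry the two leaves next to $b$ and the two buds
next to $\ell$. Then delete $b$ with one of the leaves and $\ell$ with one of
the buds.

We claim that \emph{two blossoming maps with the same skeleton, whose stems
differ in a bounded number of corners of the skeleton, are joined by a local
path.} First we make the numbers of stems in each corner agree modulo $2$. For
even $p$, the colours already force this. For odd $p$, it fails at an even
number of corners, which we correct two at a time by creating a bud and a leaf
and carrying one to each. Next, we insert pairs in either map until the numbers
agree. The two maps now have equally many buds, so a bounded number of trades
makes them equal.

\emph{Step 2: moving the end of an edge.} Let $S$ be a one-face submap of the
skeleton. Let $h$ be an end of an edge outside $S$, lying in a corner of $S$.
Insert a leaf and then a bud $b$ just before $h$. The leaf stays, taking the
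place of $h$, while the block formed by $b$ and $h$ follows the contour of $S$.
The block is slid along the edges of $S$. When it meets a stem $s$, we use
Step~1 to replace
\[
(b,h,s)\ \text{ by }\ (s,h,b),\qquad\text{or}\qquad(h,b,s)\ \text{ by }\ (s,b,h).
\]
These replacements do not change the skeleton, since $h$ shifts by zero or two
positions.

The block can advance as long as it does not meet another end of an edge outside
$S$. At every stage only a bounded number of vertices differ from those of the
initial map, so the path is local. In particular, an end of a bridge can be
moved to any corner on its own side of the bridge.

\emph{Step 3: gathering the handles.} Let $B$ and $B'$ be close. After removing
a few more vertices, we may assume that at least one vertex is removed from each
and that the common part is a forest. We call its components \emph{pieces}.
There are boundedly many. Fix an ordering of the pieces and a corner in each. We
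describe a transformation of $B$, and treat $B'$ in the same way.

Choose one of the removed vertices as \emph{hub}. Let $S$ be a spanning tree of
the skeleton which contains all the pieces. By Step~2, move the $4g$ ends of the
other edges into a single corner of $S$ at the hub. We move them one at a time,
starting with the one which is nearest along the contour, so that they never
block each other. These edges are now loops at the hub.

If $g\ge1$, two of these loops interlace, since otherwise an innermost one would
bound a face of the skeleton by itself. Add these two loops to $S$, which still
has one face. Move all remaining ends into the corner of $S$ which follows them,
and repeat. In the end the hub carries $g$ successive pairs of interlaced loops,
and every other edge is a bridge.

\emph{Step 4: gathering the pieces.} Boundedly many of these bridges are not
contained in a piece. Move the end of each of them which is on the side of the
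hub to the corner of the hub just after the loops. Now each piece, and each
removed vertex other than the hub, hangs from the hub by a single edge. We
perform the moves in such an order that the pieces appear in the order fixed
above. Next, move the other end of the edge holding each piece to the corner
fixed in that piece. Finally, contract all these edges.

Every dangling half-edge of a piece has been replaced by a leaf, and the edges
within pieces have kept their orientations and colours. So the maps obtained
from $B$ and $B'$ can differ only by the stems at the hub and by the
orientations and colours of the $2g$ loops.

\emph{Step 5: adjusting the hub.} Let $h$ be an end of one of the loops. Split
$h$ off to a new vertex and contract the old edge of $h$. The new edge becomes a
loop in the same position, with the same colours and with an orientation of our
choice. If $p$ is even, we may instead insert stems around $h$ and split off $h$
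together with one stem on each side. The new loop then has its two colours
exchanged. In this way we make the two skeletons equal, and Step~1 completes the
path from $B$ to $B'$.

We have used a bounded number of local paths and elementary moves. So the whole
path is local, and it lies in $\fB_{m,K'}$ for a constant $K'$.
\end{proof}

\end{document}
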